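# Corner minors and long-range order in sigma models over noncompact symmetric spaces

Claude

*Autonomous unpublished manuscript*

We show that every Riemannian symmetric space of noncompact type, of any rank, is the target of a lattice sigma model that is ordered in dimensions $d\ge3$. Models with such targets go back to the work of Wegner and Schäfer on disordered conductors ([We], [SW]). The ten classical series of targets correspond to the ten symmetry classes of that theory [Zi]. Spencer and Zirnbauer [SZ] proved order for the hyperbolic plane. As far as I know, the question has remained open for every irreducible target of rank $\ge2$. It is posed precisely in Subsection 0.1.

We consider two lattice versions of the Dirichlet energy. For the one given by the Berezin kernel, we prove order at low temperature for all targets. For the quadratic one, used in [SZ], we prove order at every temperature when the symmetry group is complex. For the quadratic energy and the remaining targets of higher rank, among them $\mathrm U(n,n)/\mathrm U(n)\times\mathrm U(n)$, I have no proof.

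The method comes from Neretin [Ne]. He gives each corner minor of a matrix its own exponent and removes the rows one at a time by the block determinant formula. Here the spare exponents allow us to divide the Berezin kernel by the kernel of a single matrix entry without losing positive definiteness. For complex groups, we keep the corner minors as variables and integrate out everything else.

**Plan of the paper.** The estimates are listed in §0. In §1 we realize all targets inside one matrix cone. The separation of variables, on which the general case rests, is in §2. The Berezin weight is treated in §3 and the quadratic weight in §4. In §5 we construct the Gibbs states and show that the condition $d\ge3$ is necessary.

## §0. List of Estimates

**0.0. Notation.** Let $C_N$ be the cone of positive definite Hermitian $N\times N$ matrices. Vectors are rows. The upper left $j\times j$ block of $P$ is $[P]_j$, and
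$$u_j(P)=\det[P]_j/\det[P]_{j-1},\qquad u_1(P)=P_{11}.$$

Let $G\subset \mathrm{GL}(N,\mathbb C)$ be a closed connected real reductive group, stable under $g\mapsto g^*$. Put $K=G\cap \mathrm U(N)$, and let $\mathfrak p$ be the space of Hermitian elements of the Lie algebra. The *target* is
$$X=\{gg^*:g\in G\}=\exp\mathfrak p\simeq G/K,\qquad m=\dim X\ge1 .$$
The group acts by $P\mapsto gPg^*$, and $dP$ is an invariant measure. For $P,Q\in X$, write the eigenvalues of $P^{-1}Q$ as $e^{r_1},\dots,e^{r_N}$ and put
$$\operatorname{dist}(P,Q)=\max_j|r_j| .$$

On a finite connected graph with given conductances, $R_{xy}$ is the effective resistance between $x$ and $y$. By $\Lambda_L$ we denote the torus $(\mathbb Z/L\mathbb Z)^d$ with unit conductances, where $L\ge4$ is even. Its largest resistance is $R_{\max}$. Recall that $R_{\max}$ is bounded in $L$ for $d\ge3$ and tends to infinity for $d\le2$.

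**0.1. The models and the problem.** Define the *quadratic weight* and the *Berezin weight* by
$$w(P,Q)=\exp\Big\{-\frac\beta2\operatorname{tr}(P^{-1}Q+Q^{-1}P)\Big\}=\prod_j e^{-\beta\cosh r_j},\qquad \beta>0,\tag{0.1}$$
$$w(P,Q)=\bigg(\frac{\sqrt{\det P\det Q}}{\det\frac12(P+Q)}\bigg)^{\alpha}=\prod_j\Big(\cosh \frac{r_j}2\Big)^{-\alpha},\qquad \alpha\ge2m.\tag{0.2}$$
With $\alpha=4\beta$, both discretize the energy $\frac\beta2\sum r_j^2$. For $G=\mathrm U(p,q)$, (0.1) is the weight of the Wegner–Schäfer model. In the same case, (0.2) is the Berezin function $\det(1-zz^*)^\alpha$ of the matrix ball.

Let $\Lambda$ be a finite connected graph. Fix a vertex $o$ and set $P_o=1$. The *sigma model* is the probability measure
$$\frac1Z\prod_{\text{edges }\{x,y\}}w(P_x,P_y)\prod_{x\ne o}dP_x .\tag{0.3}$$
We write $\mathbb P$ and $\mathbb E$ for its probability and expectation. For $G$-invariant observables, they do not depend on $o$ (Lemma 1.2).

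The problem is to prove that, for $d\ge3$, the exponential moments of $\operatorname{dist}(P_x,P_y)$ are bounded uniformly in $L$ and in $x,y\in\Lambda_L$.

**0.2. The Berezin weight: arbitrary targets.**

**Theorem 0.1.** *Let $X$ be arbitrary, let $\Lambda=\Lambda_L$, and take the weight (0.2) with $\alpha\ge N+(4m+2)R_{\max}$. Then for all $x\neq y$, $a\ge0$ and $\delta>0$,*
$$\mathbb P\{\operatorname{dist}(P_x,P_y)\ge a+\delta\}\le C\Big(\cosh\frac a2\Big)^{-(\alpha-N)/(2R_{xy})},\tag{0.4}$$
*where $C$ depends only on $G\subset\mathrm{GL}(N,\mathbb C)$ and on $\delta$.*

Thus for $d\ge3$ any given exponential moment is uniformly bounded once $\alpha$ is large. Moreover, the spins align as $\alpha\to\infty$, uniformly in their separation.

**0.3. The quadratic weight: complex groups.**

**Theorem 0.2.** *Let $G$ be a complex group acting irreducibly on $\mathbb C^N$. Take the weight (0.1) on any finite connected graph, with arbitrary couplings $\beta_{xy}>0$, and use these couplings as conductances. Then for every real $k\ge1$,*
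$$\mathbb E\Big(\frac1N\operatorname{tr}P_y^{-1}P_x\Big)^k\le\exp\Big\{\frac{R_{xy}}2\Big(\frac{km}N+k(k-1)\Big)\Big\}.\tag{0.5}$$
*If $G=\mathrm{GL}(n,\mathbb C)$, then for all real $\lambda_1\ge\dots\ge\lambda_n$, with $\lambda_{n+1}=0$,*
$$\mathbb E\prod_{j=1}^n\det[P_x]_j^{\lambda_j-\lambda_{j+1}}\le\exp\Big\{\frac{R_{xo}}2\sum_{j=1}^n\lambda_j(\lambda_j+n+1-2j)\Big\}.\tag{0.6}$$

This covers the series $\mathrm{GL}(n,\mathbb C)/\mathrm U(n)$, $\mathrm{Sp}(2n,\mathbb C)/\mathrm{Sp}(n)$, $\mathrm{SO}(n,\mathbb C)/\mathrm{SO}(n)$ with $n\ge3$, and the five exceptional complex groups.

An external field $\varepsilon$ on $\Lambda_L$ is the same as an extra vertex $o$ joined to every site with coupling $\varepsilon$. In that case $R_{xo}\le(\varepsilon L^d)^{-1}+R_{\max}/\beta$. So (0.5) also gives uniform bounds for $\varepsilon\ge L^{-d}$, which is the regime of [SZ].

**0.4. Known cases and earlier methods.**

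a) Spencer and Zirnbauer [SZ] treated $\mathrm{SU}(1,1)/\mathrm U(1)$ with the weight (0.1) and large $\beta$. They perform one Gaussian integration in horospherical coordinates and apply the Brascamp–Lieb inequality [BL]. Convexity of the resulting determinant extends this to all $\beta$ and all real hyperbolic spaces; see [DSZ] and the survey [BH]. We follow this scheme in §4. In higher rank the required integral is not Gaussian.

b) Order is known for the supersymmetric hyperbolic plane [DSZ]. Theorems of Mermin–Wagner type for hyperbolic targets are proved in [BHS]. These models also have rank one.

c) For compact targets, order follows from the Gaussian domination of Fröhlich, Simon and Spencer ([FSS], [FILS]). Our Lemma 3.1 is their argument. It needs a Gaussian factor in the weight. For simple groups of higher rank, property (T) excludes equivariant maps from $X$ to a Hilbert space with unbounded image. The factor extracted in §2 is not $G$-invariant.

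d) Lemma 2.1 is due to Gindikin ([Gi]; see also [FK], Chapter VII). We prove it by the recursion of [Ne], §4. In §4 we use Berndtsson's complex version of Prékopa's theorem ([B1], [B2]). The entropy argument in Subsection 5.2 is a standard one; compare [Pf].

## §1. Models of Symmetric Spaces: Sections of a Cone

**1.1. The targets.** Every symmetric space of noncompact type has the form described in 0.0: use the adjoint representation. For the classical series one can use the identity component in the defining representation, writing quaternions as $2\times2$ complex matrices.

For a unit vector $v$, put $t_v(P)=\log(vPv^*)$. Then
$$\operatorname{dist}(P,Q)=\max_v|t_v(P)-t_v(Q)|,$$
so $\operatorname{dist}$ is a metric. It is $G$-invariant. The inversion $P\mapsto P^{-1}$ preserves $X$, $dP$, $\operatorname{dist}$ and both weights.

**Lemma 1.1.** *The integral $I=\int_Xe^{-m\operatorname{dist}(1,P)}dP$ is finite.*

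*Proof.* Use polar coordinates $P=ke^tk^*$, where $t$ lies in a maximal abelian subspace of $\mathfrak p$. The Jacobian is a product of $m-\operatorname{rank}X$ factors of the form $|\sinh\frac12(t_i-t_j)|$, where $t_i,t_j$ are eigenvalues of $t$. Each factor is at most $e^{\operatorname{dist}(1,P)}$. ∎

Both weights satisfy
$$w(P,Q)\le \mathrm{const}\cdot e^{-m\operatorname{dist}(P,Q)}.\tag{1.1}$$
For (0.2) this follows from $\alpha\ge2m$. Integrating along a spanning tree, we see that $Z<\infty$.

**1.2. The global symmetry.** The group $G$ is unimodular. Normalize its Haar measure by $\int_Gf(gg^*)dg=\int_Xf\,dP$. For a configuration $\mathbf P=(P_x)$, write $g\mathbf P=(gP_xg^*)$ and $w(\mathbf P)=\prod_{\{x,y\}}w(P_x,P_y)$. Substitute $P_o=gg^*$ and translate the other spins by $g$. For every $F\ge0$ this gives
$$\int_{X^\Lambda}F(\mathbf P)\,w(\mathbf P)\prod_{x\in\Lambda}dP_x=Z\cdot\mathbb E\int_GF(g\mathbf P)\,dg.\tag{1.2}$$

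**Lemma 1.2.** *The number $Z$ and the expectations of $G$-invariant functions do not depend on $o$.*

*Proof.* Let $o'$ be another vertex, and let $\chi>0$ be a bounded integrable function on $X$. The function $c(\mathbf P)=\int_G\chi(gP_og^*)\chi(gP_{o'}g^*)\,dg$ is positive, finite and $G$-invariant. For an invariant $F_0\ge0$, apply (1.2) to $F=F_0\,\chi(P_o)\chi(P_{o'})/c$, first at $o$ and then at $o'$. In both cases the inner integral equals $F_0$. ∎

**1.3. A weak field.** Put
$$\omega(P)=\exp\Big\{-\frac m{|\Lambda|}\operatorname{dist}(1,P)\Big\},\qquad \omega(\mathbf P)=\prod_{x\in\Lambda}\omega(P_x),\qquad b=\frac1{|\Lambda|}\sum_{x\in\Lambda}\operatorname{dist}(1,P_x).$$

**Lemma 1.3.** *For every configuration,*
$$\int_G\omega(g\mathbf P)\,dg\le I,\qquad e^{-mb}\le\omega(g\mathbf P)\,e^{m\operatorname{dist}(1,gg^*)}\le e^{mb}.$$

*Proof.* The geometric mean $\omega(g\mathbf P)$ is at most the arithmetic mean of the functions $e^{-m\operatorname{dist}(1,gP_xg^*)}$. Each of these has integral $I$ over $G$. The second statement is the triangle inequality, since $\operatorname{dist}(gg^*,gP_xg^*)=\operatorname{dist}(1,P_x)$. ∎

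Let $\mathbb M$ be the probability measure on $X^\Lambda$ with density proportional to $w(\mathbf P)\omega(\mathbf P)$. No spin is fixed in this measure. By (1.2),
$$\mathbb M(A)=\frac{\mathbb E\int_G\mathbf 1_A(g\mathbf P)\,\omega(g\mathbf P)\,dg}{\mathbb E\int_G\omega(g\mathbf P)\,dg}.\tag{1.3}$$

## §2. Separation of Variables in the Cone

**2.1. Removal of a row.**

**Lemma 2.1.** *If $\lambda_j>N-j$ for all $j$, then there is a positive measure $\sigma$ on the closure of $C_N$ such that*
$$\prod_{j=1}^Nu_j(Y)^{-\lambda_j}=\int e^{-\operatorname{tr}YW}\sigma(dW),\qquad Y\in C_N.\tag{2.1}$$

*Proof.* For $N=1$ this is Euler's integral. For $N>1$, write
$$Y=\begin{pmatrix}Y'&q^*\\ q&r\end{pmatrix},\qquad u_N=r-qY'^{-1}q^* .$$
For $\xi\in\mathbb C^{N-1}$ we have
$$(\xi,1)Y(\xi,1)^*=u_N+(\xi+qY'^{-1})\,Y'\,(\xi+qY'^{-1})^* .$$
Integrating first in $\xi$ and then in $s$, we get
$$\int_0^\infty\!\!\int_{\mathbb C^{N-1}}e^{-s(\xi,1)Y(\xi,1)^*}s^{\lambda_N+N-2}\,d\xi\,ds=\pi^{N-1}\Gamma(\lambda_N)\,u_N^{-\lambda_N}(\det Y')^{-1}.$$
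So $u_N^{-\lambda_N}(\det Y')^{-1}$ is the Laplace transform of a positive measure. Dividing the left side of (2.1) by this function leaves
$$\prod_{j=1}^{N-1}u_j(Y')^{-(\lambda_j-1)}.$$
This expression has the original form, with size $N-1$ and exponents $\lambda_j-1>N-1-j$. It is a Laplace transform by induction, and a product of Laplace transforms of positive measures is again one. ∎

**2.2. Division of the Berezin kernel.**

**Lemma 2.2.** *Let $\gamma=\alpha-N>0$. For every unit vector $v$, the weight (0.2) factors as*
$$w(P,Q)=\Big(\cosh\frac{t_v(P)-t_v(Q)}2\Big)^{-\gamma}\mathcal K_v(P,Q),$$
*where $\mathcal K_v$ is a continuous positive definite kernel.*

*Proof.* We prove this on the whole cone $C_N$. The weight is $\mathrm U(N)$-invariant there, so we may take $v=(1,0,\dots,0)$. Apply Lemma 2.1 with $\lambda=(N,\alpha,\dots,\alpha)$ and $Y=P+Q$:
$$\det(P+Q)^{-\alpha}(P_{11}+Q_{11})^{\gamma}=\int e^{-\operatorname{tr}PW}e^{-\operatorname{tr}QW}\sigma(dW).$$
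This kernel is positive definite. Since
$$\cosh\tfrac12\big(t_v(P)-t_v(Q)\big)=\frac{P_{11}+Q_{11}}{2\sqrt{P_{11}Q_{11}}},$$
it differs from $\mathcal K_v$ by a factor of the form $f(P)f(Q)$. ∎

**2.3. The separated factor.** For $-1<\zeta<1$, put $\Psi(\zeta)=(\zeta^j/\sqrt j)_{j\ge1}\in\ell^2$. Then $\langle\Psi(\zeta),\Psi(\zeta')\rangle=-\log(1-\zeta\zeta')$.

Fix $s\in\mathbb R$, and let $\zeta=\tanh\frac12(t-s)$ and $\zeta'=\tanh\frac12(t'-s)$. From
$$\cosh\frac{t-t'}2=\frac{1-\zeta\zeta'}{\sqrt{(1-\zeta^2)(1-\zeta'^2)}}$$
we obtain
$$\Big(\cosh\frac{t-t'}2\Big)^{-\gamma}=\exp\Big\{-\frac\gamma2\|\Psi(\zeta)-\Psi(\zeta')\|^2\Big\}.\tag{2.2}$$
Thus the separated factor is a Gaussian kernel on a Hilbert space.

## §3. Estimates for the Berezin Weight

In this section $\Lambda=\Lambda_L$, the weight is (0.2), and $\gamma=\alpha-N$.

**3.1. Gaussian domination.**

**Lemma 3.1.** *Let $\phi:X\to\mathbb R$ be continuous. Suppose that*
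$$w(P,Q)=e^{-\frac\gamma2(\phi(P)-\phi(Q))^2}\mathcal K(P,Q)$$
*with $\mathcal K$ positive definite. Then for $x\ne y$ and $c\ge0$,*
$$\mathbb M\{\phi(P_x)-\phi(P_y)\ge c\}\le e^{-\gamma c^2/(2R_{xy})}.$$

*Proof.* By monotone convergence, we may replace $\omega$ by its restriction to a large compact set. For $h:\Lambda\to\mathbb R$, put
$$Z(h)=\int\prod_{\{z,z'\}}e^{-\frac\gamma2(\phi(P_z)+h_z-\phi(P_{z'})-h_{z'})^2}\mathcal K(P_z,P_{z'})\prod_z\omega(P_z)\,dP_z .$$

Cut the torus into two halves by a pair of parallel hyperplanes that bisect edges. Each cut edge joins a vertex to its mirror image. It carries a kernel that is positive definite in the variables $(P,h)$. The product of these kernels is a positive definite kernel on the configurations of one half. The Cauchy–Schwarz inequality gives
$$Z(h)^2\le Z(h^+)Z(h^-),$$
where $h^\pm$ are the symmetric functions that agree with $h$ on one half or the other.

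The function $Z(h)$ is continuous, depends only on the gradient $\nabla h$, and tends to $0$ as $\nabla h\to\infty$. Among its maximizers, choose one with the fewest edges on which $\nabla h\neq0$. If there is such an edge, cut the torus through it. Then both $h^\pm$ are maximizers, and one of them has fewer such edges. This is a contradiction. Hence $Z(h)\le Z(0)$ for all $h$, that is,
$$\int\exp\Big\{-\gamma\sum_e\nabla_e\phi\,\nabla_eh\Big\}d\mathbb M\le\exp\Big\{\frac\gamma2\sum_e(\nabla_eh)^2\Big\}.$$

Let $\xi$ be the potential of the unit current from $x$ to $y$. Then $\sum_e\nabla_ef\,\nabla_e\xi=f_x-f_y$ for all $f$, and $\sum_e(\nabla_e\xi)^2=R_{xy}$. Taking $h=-\lambda\xi/\gamma$ gives
$$\int e^{\lambda(\phi(P_x)-\phi(P_y))}d\mathbb M\le e^{\lambda^2R_{xy}/(2\gamma)}.$$
Apply Markov's inequality with $\lambda=\gamma c/R_{xy}$. ∎

**3.2. A single matrix entry.**

**Lemma 3.2.** *For every unit vector $v$, all $s\in\mathbb R$, $a\ge0$ and $x\ne y$,*
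$$\mathbb M\{t_v(P_x)\ge s+a,\ t_v(P_y)\le s\}\le\Big(\cosh\frac a2\Big)^{-\gamma/R_{xy}}.$$

*Proof.* We may assume $a>0$. Put
$$\zeta(P)=\tanh\tfrac12(t_v(P)-s),\qquad\theta=\tanh\tfrac a2,\qquad c=\|\Psi(\theta)\|.$$
Then $c^2=2\log\cosh\frac a2$. Let
$$\phi(P)=c^{-1}\langle\Psi(\zeta(P)),\Psi(\theta)\rangle=-c^{-1}\log(1-\theta\zeta(P)).$$

In (2.2), split $\Psi$ into its component along $\Psi(\theta)$ and the orthogonal component. The Gaussian kernel of the orthogonal component is positive definite. Together with Lemma 2.2, this shows that $\phi$ satisfies the hypothesis of Lemma 3.1.

On the event in question, $\zeta(P_x)\ge\theta$ and $\zeta(P_y)\le0$. Therefore $\phi(P_x)\ge c$ and $\phi(P_y)\le0$, and Lemma 3.1 applies. ∎

**3.3. Return to the invariant model.** By Lemma 1.2, we may take $o=y$.

**Lemma 3.3.** *For every $\delta>0$ there is $C_\delta$, depending only on $G$ and $\delta$, such that for $x\ne y$ and $a\ge0$,*
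$$\mathbb E\big[e^{-mb};\ \operatorname{dist}(1,P_x)\ge a+\delta\big]\le C_\delta\Big(\cosh\frac a2\Big)^{-\gamma/R_{xy}}.\tag{3.1}$$

*Proof.* Put $\epsilon=\delta/3$. The set $\mathcal U=\{g:\operatorname{dist}(1,gg^*)\le\epsilon\}$ has positive Haar measure $|\mathcal U|$. Choose a finite set $\mathcal V$ of unit vectors such that every unit vector $v'$ satisfies $|v'v^*|^2\ge e^{-\epsilon}$ for some $v\in\mathcal V$. Then
$$\max_{v\in\mathcal V}t_v(P)\ge\log\|P\|-\epsilon\qquad\text{for all }P\in C_N .$$

Let $A$ be the union over $v\in\mathcal V$ of the events $\{t_v(P_x)\ge\epsilon+a,\ t_v(P_y)\le\epsilon\}$.

Suppose that $P_y=1$, $\log\|P_x\|\ge a+\delta$ and $g\in\mathcal U$. Then $\log\|gP_xg^*\|\ge a+2\epsilon$, and $t_v(gg^*)\le\epsilon$ for all $v$. So $g\mathbf P\in A$. By Lemma 1.3, also $\omega(g\mathbf P)\ge e^{-m\epsilon-mb}$.

The denominator in (1.3) is at most $I$. Using Lemma 3.2, we obtain
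$$|\mathcal U|\,e^{-m\epsilon}\,\mathbb E\big[e^{-mb};\ \log\|P_x\|\ge a+\delta\big]\le I\,\mathbb M(A)\le I\,|\mathcal V|\Big(\cosh\frac a2\Big)^{-\gamma/R_{xy}}.$$

The inversion preserves the measure (0.3) and the function $b$. So the same bound holds for $P_x^{-1}$. Finally, $\operatorname{dist}(1,P)=\max(\log\|P\|,\log\|P^{-1}\|)$. ∎

**3.4. Proof of Theorem 0.1.** It remains to remove the factor $e^{-mb}$ from (3.1). By hypothesis, $\gamma/R_{xy}\ge4m+2$. With $\delta=1$, the right side of (3.1) is therefore at most $\mathrm{const}\cdot e^{-(2m+1)a}$. Summing over integers $a\ge0$ gives
$$\mathbb E\,e^{2m\operatorname{dist}(1,P_x)-mb}\le C_*,$$
where $C_*\geq1$ depends only on $G$. This bound is trivially true for $x=y$ as well.

Now average over $x$. By Jensen's inequality, the average of $e^{2m\operatorname{dist}(1,P_x)}$ is at least $e^{2mb}$. Hence
$$\mathbb E\,e^{mb}\le C_* .\tag{3.2}$$
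For any event $B$ we have $\mathbb P(B)^2\le\mathbb E[e^{-mb};B]\cdot\mathbb E\,e^{mb}$. Thus (3.1) and (3.2) imply (0.4). ∎

## §4. Estimates for the Quadratic Weight

In this section $G$ is complex and irreducible, the graph is arbitrary, and $P_o=1$.

**4.1. Triangular coordinates.** Let $\mathfrak a\subset\mathfrak p$ be a maximal abelian subspace, with scalar product $\langle t,t'\rangle=\operatorname{tr}tt'$. We regard roots and weights as vectors in $\mathfrak a$. Fix a system of positive roots and let $\rho$ be half their sum.

After a unitary change of basis, we may assume the following:

- $\mathfrak a$ consists of diagonal matrices;
- the group $\mathcal N$ generated by the negative root vectors consists of lower unitriangular matrices;
- the first basis vector has the highest weight $\mu$.

By the Iwasawa decomposition, each $P\in X$ is uniquely of the form
$$P=\ell\,e^{t}\ell^*,\qquad\ell\in\mathcal N,\quad t=t(P)\in\mathfrak a .$$
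The diagonal entries of $e^t$ are the ratios of corner minors $u_j(P)$. In particular, $e^{\langle\mu,t\rangle}=P_{11}$.

The invariant measure is $dt\,d\ell$ times the exponential of a linear function of $t$. Here $d\ell$ is the Haar measure on $\mathcal N$. It is Lebesgue measure in the complex root coordinates of $\log\ell$.

The quantity $\operatorname{tr}P_x^{-1}P_y$ is the squared Hilbert–Schmidt norm of the triangular matrix $e^{-t_x/2}\ell_x^{-1}\ell_ye^{t_y/2}$. Separating its diagonal, we get
$$-\log w(\mathbf P)=\sum_{\{x,y\}}\beta_{xy}\operatorname{tr}\cosh(t_x-t_y)+U(t,\ell),\tag{4.1}$$
$$U(t,\ell)=\frac12\sum_{(x,y)}\beta_{xy}\sum_{i>j}\Big|\big(e^{-t_x/2}\ell_x^{-1}\ell_ye^{t_y/2}\big)_{ij}\Big|^2 .\tag{4.2}$$
In (4.2), each edge is taken with both orientations.

**4.2. Integration of the triangular variables.** For $\mathrm{GL}(n,\mathbb C)$, the integral over the last rows of the $\ell_x$ is Gaussian, as in Lemma 2.1. However, on a graph with cycles its value depends on the preceding rows, so the next step is no longer explicit. We need only a convexity property of the final result, and it follows from the next theorem.

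**Theorem** (Berndtsson [B2], Theorem 1.1, for the domain $\mathbb C^p\times\mathbb C^q$). *Let $U(\tau,z)$ be plurisubharmonic on $\mathbb C^p\times\mathbb C^q$. Put*
$$B_\tau(z)=\sup\Big\{|f(z)|^2:\ f\text{ entire on }\mathbb C^q,\ \int|f|^2e^{-U(\tau,\cdot)}\le1\Big\}.$$
*Then $\log B_\tau(z)$ is plurisubharmonic in $(\tau,z)$ or identically $-\infty$.*

**Lemma 4.1.** *The function $\Phi(t)=-\log\int e^{-U(t,\ell)}\prod_{x\ne o}d\ell_x$ is finite and convex.*

*Proof.* Choose a spanning tree, and use the elements $\ell_x^{-1}\ell_y$ along its edges as new variables. This substitution preserves the measure. Since $\log\ell$ is a polynomial in $\ell-1$, the integral $\int_{\mathcal N}e^{-c\|\ell-1\|^2}d\ell$ converges for every $c>0$. So $\Phi$ is finite.

In (4.2), replace $t_x$ by $\tau_x\in\mathfrak a+i\mathfrak a$. Let $z$ denote the root coordinates of all the $\log\ell_x$. Then $U$ is a sum of squared moduli of entire functions of $(\tau,z)$, so it is plurisubharmonic. It depends on $\tau$ only through the real part $t$.

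Choose $t^0\in\mathfrak a$ whose scalar product with each positive root is a positive integer. The simultaneous conjugation $\ell_x\mapsto e^{-i\theta t^0}\ell_xe^{i\theta t^0}$ preserves $U$ and the measure. It multiplies each coordinate of $z$ by a positive integer power of $e^{i\theta}$. Hence the average of an entire function $f$ over this circle is $f(0)$. If $f\in L^2(e^{-U})$, it follows that
$$\int fe^{-U}=f(0)\int e^{-U}.$$

By the Cauchy–Schwarz inequality, the supremum defining $B_\tau(0)$ is attained at a constant function. Thus $\log B_\tau(0)=\Phi(t)$. This function is plurisubharmonic in $\tau$ and independent of the imaginary part. Therefore it is convex. ∎

**4.3. Comparison with a Gaussian field.** Fix $x\neq o$ and put $R=R_{xo}$. For $\lambda\in\mathfrak a$, define
$$F(\lambda)=\log\mathbb E\,e^{\langle\lambda-\rho,\,t_x\rangle}-\frac R2|\lambda|^2 .$$

**Lemma 4.2.** *The function $F$ is finite, smooth and concave.*

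*Proof.* Let $\mathcal D(t)=\sum_{\{y,z\}}\beta_{yz}|t_y-t_z|^2$ on the space of fields with $t_o=0$. The function $\cosh s-s^2/2$ is convex. By (4.1) and Lemma 4.1, the field $t$ has a density $e^{-\mathcal D(t)/2}f(t)$ with $f$ log-concave. Such an $f$ is bounded by the exponential of an affine function. So all exponential moments are finite, and $F$ is smooth.

Let $\xi$ be the potential of the unit current from $x$ to $o$, with $\xi_o=0$. Completing the square gives
$$\mathbb E\,e^{\langle\lambda,t_x\rangle}=e^{R|\lambda|^2/2}\int e^{-\mathcal D(s)/2}f(s+\xi\lambda)\,ds .$$
By Prékopa's theorem [Pr], integrating a log-concave function over some of its variables gives a log-concave function. So the last integral is log-concave in $\lambda$. Replacing $\lambda$ by $\lambda-\rho$ changes the quadratic term only by an affine function. ∎

**4.4. Use of the Weyl group.** The spherical functions of $X$ are
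$$\varphi_\lambda(P)=\int_Ke^{\langle\lambda-\rho,\,t(kPk^*)\rangle}dk .$$
They are invariant under the Weyl group acting on $\lambda$, and $\varphi_\lambda(P^{-1})=\varphi_{-\lambda}(P)$ (Harish-Chandra; see [He], Chapter IV, §4).

The law of $P_x$ is invariant under $K$ and under inversion. Therefore $\mathbb E\,e^{\langle\lambda-\rho,t_x\rangle}=\mathbb E\,\varphi_\lambda(P_x)$, and $F$ is even and invariant under the Weyl group.

**Proposition 4.3.** *For every dominant $\lambda\in\mathfrak a$,*
$$\mathbb E\,e^{\langle\lambda,t_x\rangle}\le\exp\Big\{\frac R2\big(|\lambda|^2+2\langle\lambda,\rho\rangle\big)\Big\}.\tag{4.3}$$

*Proof.* The reflection in a simple root $\eta$ takes $\rho$ to $\rho-\eta$. By concavity,
$$F(\rho)=F(\rho-\eta)\le F(\rho)-\langle\nabla F(\rho),\eta\rangle .$$
So $\langle\nabla F(\rho),\eta\rangle\le0$.

Next let $c\in\mathfrak a$ be orthogonal to all roots. The longest element of the Weyl group takes $-\rho-c$ to $\rho-c$. Hence $F(\rho+c)=F(\rho-c)$ for all such $c$, and $\langle\nabla F(\rho),c\rangle=0$.

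A dominant $\lambda$ is the sum of such a vector $c$ and a nonnegative combination of simple roots. Consequently
$$F(\rho+\lambda)\le F(\rho)+\langle\nabla F(\rho),\lambda\rangle\le F(\rho)=-\frac R2|\rho|^2 ,$$
which is (4.3). ∎

**4.5. Proof of Theorem 0.2.** For $\mathrm{GL}(n,\mathbb C)$ we have $2\rho_j=n+1-2j$, and (4.3) is exactly (0.6).

To prove (0.5), take $o=y$. By irreducibility, the average of $(k_1Pk_1^*)_{11}$ over $k_1\in K$ is $\frac1N\operatorname{tr}P$. Jensen's inequality and (4.3) give
$$\mathbb E\Big(\frac1N\operatorname{tr}P_x\Big)^k\le\mathbb E\,(P_x)_{11}^k=\mathbb E\,e^{\langle k\mu,t_x\rangle}\le\exp\Big\{\frac R2\big(k^2|\mu|^2+2k\langle\mu,\rho\rangle\big)\Big\}.$$

Let $Y_1,\dots,Y_m$ be an orthonormal basis of $\mathfrak p$. The Casimir operator $\sum Y_i^2$ is the scalar $|\mu|^2+2\langle\mu,\rho\rangle$, and its trace is $m$. So this scalar equals $m/N$. The exponent above is therefore
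$$\frac R2\Big(\frac{km}N+k(k-1)|\mu|^2\Big).$$
Finally $|\mu|\le1$, because $\mu$ is the orthogonal projection of $\operatorname{diag}(1,0,\dots,0)$ onto $\mathfrak a$. ∎

## §5. Gibbs States

**5.1. Symmetry breaking for $d\ge3$.** A *Gibbs state* is a probability measure on $X^{\mathbb Z^d}$ with the following property. Given the spins outside a finite box, the spins inside have density proportional to the product of $w$ over the edges meeting the box.

**Theorem 5.1.** *Let $d\ge3$, and suppose that one of the following holds.*

a) *The target $X$ is arbitrary, and the weight is (0.2) with $\alpha\ge N+(4m+2)\sup_LR_{\max}$.*

b) *The group $G$ is complex and irreducible, and the weight is (0.1) with any $\beta>0$.*

*Then there is a translation-invariant Gibbs state whose stabilizer in $G$ is exactly $K$. Its $G$-orbit is a family of distinct Gibbs states parametrized by $X$.*

*Proof.* In both cases, $\mathbb E\,e^{mb}\le C_*$ on $\Lambda_L$, with $C_*$ independent of $L$. In case a) this is (3.2). In case b) it follows from (0.5), Jensen's inequality, and the bound $e^{m\operatorname{dist}(1,P)}\le(\operatorname{tr}P)^m+(\operatorname{tr}P^{-1})^m$.

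Let $\mathbb M_L$ be the measure of Subsection 1.3 on $\Lambda_L$. It is invariant under translations and under $K$. We have $\mathbb E\,e^{-mb}\ge1/C_*$. So (1.3) and Lemma 1.3 give
$$\mathbb M_L\{\operatorname{dist}(1,P_o)>s\}\le\frac{C_*^2}I\int_{\operatorname{dist}(1,P)>s}e^{-m\operatorname{dist}(1,P)}dP .$$
The right side does not depend on $L$ and tends to $0$ as $s\to\infty$. Hence the periodic extensions of the $\mathbb M_L$ are tight. Let $\mathbb M_\infty$ be a weak limit point. It is invariant under translations and under $K$.

Fix a box, and let the boundary spins range over a compact set. Apply (1.1) along a forest joining the sites of the box to the boundary. This shows that the unnormalized conditional densities are dominated by a single integrable function. Also $\omega\le1$, and $\omega\to1$ locally uniformly as $L\to\infty$.

Therefore the conditional laws converge in total variation to those of the model without field, uniformly on compact sets of boundary values. The limiting laws depend continuously on the boundary values. It follows that $\mathbb M_\infty$ is a Gibbs state.

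Choose a compact set $\mathcal C\subset X$ that contains $P_o$ with probability greater than $\frac12$. If $g$ preserves $\mathbb M_\infty$, then $g\mathcal Cg^*$ meets $\mathcal C$. So the stabilizer is compact. It contains the maximal compact subgroup $K$, and hence equals $K$. ∎

**5.2. Dimensions one and two.**

**Proposition 5.2.** *Let $d\le2$. For every target, either weight, and any fixed coupling, $\max_x\mathbb E\,e^{4\operatorname{dist}(P_o,P_x)}\to\infty$ as $L\to\infty$.*

*Proof.* Suppose that these moments stay bounded along a subsequence. Choose $x=x(L)$ with $R_{xo}\to\infty$. Choose $\xi:\Lambda_L\to[0,1]$ with $\xi_o=0$, $\xi_x=1$ and $\sum_e(\nabla_e\xi)^2=1/R_{xo}$. Take $Y\in\mathfrak p$ and a unit vector $v$ with $vY=v/2$.

The maps
$$T_\pm:\ P_z\mapsto e^{\pm\xi_zY}P_ze^{\pm\xi_zY}$$
preserve $\prod dP_z$, fix $P_o$, and shift $t_v(P_x)$ by $\pm1$.

Put $H=-\log w(\mathbf P)$. By $G$-invariance, the edge $\{z,z'\}$ contributes $f(\pm(\xi_z-\xi_{z'}))$ to $H\circ T_\pm$, where
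$$f(s)=-\log w(e^{sY}P_ze^{sY},P_{z'}).$$
Differentiating (0.1) or (0.2) twice gives, for $|s|\le1$,
$$|f''(s)|\le\mathrm{const}\cdot\big(e^{4\operatorname{dist}(1,P_z)}+e^{4\operatorname{dist}(1,P_{z'})}\big).$$
Hence
$$\mathbb E\,(H\circ T_++H\circ T_--2H)\le \mathrm{const}/R_{xo}\to0 .$$

The left side is the sum of the relative entropies of the measure (0.3) with respect to its images under $T_\pm$. By Pinsker's inequality, the law of $t_v(P_x)$ and its shift by $1$ become arbitrarily close in total variation. This is impossible, because $|t_v(P_x)|\le\operatorname{dist}(1,P_x)$ is tight. ∎

**Remark.** The threshold for $\alpha$ in Theorem 0.1 is not claimed to be optimal. The argument of §3 needs a positive definite weight, and that of §4 needs a complex structure on $\mathcal N$ compatible with the matrix entries. For this reason, the quadratic weight for non-complex groups of higher rank is left open.
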